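\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\Mp}{\mathfrak M_{\sec>0}}
\newcommand{\Mn}{\mathfrak M_{\sec\geq0}}
\newcommand{\Mab}{M_{\underline a,\underline b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Moduli spaces of positively curved metrics]{Moduli Spaces of Positively and Nonnegatively Curved Metrics on Spheres and Highly Connected 7-Manifolds}
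\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of metrics of positive sectional curvature has infinitely many connected components for $S^{4k-1}$, for every $k\geq2$, and for every exotic 7-sphere. These components stay distinct among nonnegatively curved metrics. In all other dimensions $n\geq8$ we find homotopy classes of infinite order in the observer moduli space of positively curved metrics on $S^n$. We also prove that the moduli space of nonnegatively curved metrics has infinitely many components for every rational homology sphere in the family of Goette, Kerin and Shankar, which removes the coprimality and odd order hypotheses from a theorem of Goodman.
\end{abstract}

\maketitle

Every smooth manifold homeomorphic to $S^7$ carries a metric of nonnegative sectional curvature. This was shown by Gromoll and Meyer \cite{GM} for one exotic sphere, and by Grove and Ziller \cite{GZ} for the Milnor spheres. Goette, Kerin and Shankar \cite{GKS} settled the general case using a six-parameter family of nonnegatively curved 2-connected 7-manifolds $\Mab$. Recently He, Liu and Yau \cite{HLY} constructed positively curved metrics on all homotopy 7-spheres. Their method was extended in \cite{DHZ,GG1} to all \emph{star spheres}, a class of homotopy spheres built from representations of $S^3$ (see Section \ref{star}).

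Here we ask how many such metrics there are up to deformation. Let $\Mn(M)$ and $\Mp(M)$ be the quotients by $\mathrm{Diff}(M)$ of the spaces of metrics with $\sec\geq0$ and $\sec>0$. Goodman \cite{G2} proved that $\Mn(\Mab)$ has infinitely many components if $\gcd(a_1,b_1)=1$ and $H^4(\Mab,\Z)$ has odd order, and deduced the same for all homotopy 7-spheres. The Milnor spheres had been treated in \cite{D,G1}. We first extend the result on spheres to positive curvature and to all dimensions $4k-1\geq7$.

\begin{main}\label{A}
Let $k\geq2$ and let $\Sigma$ be one of the following:
\begin{enumerate}
\item the standard sphere $S^{4k-1}$;
\item a smooth manifold homeomorphic to $S^7$;
\item a star sphere of the representation $\R^3\oplus\HH^{k-1}$.
\end{enumerate}
Then infinitely many components of $\Mn(\Sigma)$ contain positively curved metrics. In particular, both $\Mp(\Sigma)$ and $\Mn(\Sigma)$ have infinitely many connected components.
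\end{main}

We know of no earlier proof that $\Mp$ is disconnected for any sphere, or that $\Mn(S^{4k-1})$ is disconnected for any $k\geq3$. The statement fails for $k=1$, since Ricci flow deforms a positively curved $S^3$ to a round one. Case (3) contains half of all oriented homotopy 11-spheres \cite{DHZ}, and it contains exotic spheres whenever $k\geq3$ is not divisible by 64 \cite{GG2}.

The components are separated by the invariant $s$ of Kreck and Stolz \cite{KS}, who used it to show that $\Mp$ is disconnected for some Aloff--Wallach spaces. On a homotopy 7-sphere, $s$ reduces modulo $\Z$ to the Eells--Kuiper invariant $\mu$. We show that positive sectional curvature places no further restriction on it.

\begin{main}\label{B}
Let $\Sigma$ be an oriented homotopy 7-sphere. Every number in the coset $\mu(\Sigma)+\Z$ is the $s$ invariant of a metric on $\Sigma$ with $\sec>0$ and an effective isometric action of $\mathrm{SO}(3)$.
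\end{main}

Next we remove both arithmetic hypotheses from Goodman's theorem.

\begin{main}\label{C}
If $H^4(\Mab,\Z)$ is finite, then $\Mn(\Mab)$ has infinitely many connected components.
\end{main}

This covers every $\Mab$ with nonstandard linking form, since those have $\gcd(a_1,b_1)>1$ \cite{GKSl}. For them, \cite[Theorem C]{G2} gave the conclusion only for some manifold sharing certain invariants with $\Mab$.

Theorem \ref{A} has an analogue in the other dimensions. The observer moduli space $\Mp^{x_0}(S^n)$ is defined by dividing only by those diffeomorphisms which fix a point $x_0$ and act trivially on its tangent space.

\begin{main}\label{Dthm}
Let $n\geq8$ and $j\in\{1,2,3\}$ with $n+j\equiv3\bmod4$. Then, for a suitable base point, $\pi_j(\Mp^{x_0}(S^n))$ contains an element of infinite order.
\end{main}

Two natural questions remain open. Wraith \cite{W} found infinitely many components for positive Ricci curvature on every homotopy $(4k-1)$-sphere, $k\geq2$, that bounds a parallelizable manifold. Theorem \ref{A} gives the full analogue for sectional curvature only when $k=2$. For larger $k$ we do not know whether all these spheres admit even one nonnegatively curved metric. We also do not treat the $\Mab$ with infinite $H^4$. For them $s$ is undefined unless $\underline a=\underline b$.

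The positively curved metrics we use are a variant of those in \cite{HLY,DHZ,GG1}. The coboundary used for $k\geq3$ comes from \cite{DHZ,CDZ,GG2}, and Galaz-Garc\'ia \cite{GG2} used it to compute the Eells--Kuiper invariant in $\Q/\Z$. What we add is that an argument of Lawson and Yau \cite{LY} makes the Dirac index vanish on every $S^3$-equivariant coboundary. The characteristic numbers then determine $s$ as a rational number, and so carry information even when the sphere is standard. The cited papers from 2026 are preprints, so we prove everything we need from them.

Section \ref{pre} collects background, and Section \ref{ks} proves the vanishing of the index. The metrics are constructed in Section \ref{curv}. Theorems \ref{A} and \ref{B} are proved in Section \ref{comp}, and Theorem \ref{Dthm} in Section \ref{fam}. In Section \ref{mab} we compute the spin characteristic class of every $\Mab$ and prove Theorem \ref{C}.

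\section{Preliminaries}\label{pre}

Throughout, $G=S^3$ is the group of unit quaternions, $\mathfrak g$ is its Lie algebra, and $Q$ is its biinvariant metric of curvature one. Cohomology has integer coefficients unless stated otherwise.

\subsection{The Kreck--Stolz invariant}
Let $M^{4k-1}$, $k\geq2$, be a closed spin manifold with vanishing real Pontryagin classes. For a compact spin manifold $W$ with boundary $M$, put
\[t(W)=\tau_k\sign(W)-\int_W(\hat A_k+\tau_kL_k),\qquad \tau_k=\frac1{2^{2k+1}(2^{2k-1}-1)}.\]
The polynomial $\hat A_k+\tau_kL_k$ does not involve $p_k$. It is evaluated on lifts of $p_1,\dots,p_{k-1}$ to $H^*(W,M;\R)$. For $k=2$ it equals $p_1^2/896$.

To a metric $g$ on $M$ with $\scal>0$, Kreck and Stolz attach a number $s(M,g)\in\Q$. It is additive under disjoint union, changes sign with the orientation, and is constant along paths of such metrics. If $h$ is a metric on $W$ which extends $g$ and is a product near $M$, then $s(M,g)=\operatorname{ind}D_h+t(W)$ \cite[Proposition 2.13]{KS}. By the Lichnerowicz formula,
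\begin{equation}\label{st}
s(M,g)=t(W)\qquad\text{if }\scal(h)>0.
\end{equation}
The next statement combines \cite{KS} with the Ricci flow; see \cite{DKT,BG} and \cite[Section 1]{G2}.

\begin{lem}\label{comps}
Suppose $M$ is simply connected. Metrics with $\sec\geq0$ and $\scal>0$ that have different values of $|s|$ lie in different connected components of $\Mn(M)$.
\end{lem}

\subsection{Highly connected 7-manifolds}
In dimension 7, the class of $s(M,g)$ modulo $\Z$ is the Eells--Kuiper invariant $\mu(M)$. It maps the group $\Theta_7$ of oriented homotopy spheres bijectively onto $\frac1{28}\Z/\Z$ \cite{EK}. We need the following case of the unpolarised classification of Crowley and Nordstr\"om.

\begin{thm}[{\cite[Section 1.3]{CN}}]\label{CN}
Let $M,M'$ be closed oriented 2-connected 7-manifolds with finite $H^4$. Suppose $\mu(M)=\mu(M')$, and suppose some isomorphism $H^4(M)\to H^4(M')$ preserves the linking form and the spin characteristic class $\frac{p_1}2$. Then $M$ and $M'$ are diffeomorphic.
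\end{thm}

\subsection{Star spheres}\label{star}
This construction goes back to \cite{GM,DPR,Sp}. Let $V$ be an oriented orthogonal representation of $G$ of dimension $n\geq3$. Let $\mathcal G(V)$ be the group, under pointwise multiplication, of smooth maps $\theta:S(V)\to G$ satisfying $\theta(qx)=q\theta(x)q^{-1}$.

Glue a southern and a northern copy of $D(V)\times G$ by $(x,u)\mapsto(x,\theta(x)u)$. The result is a principal right $G$-bundle $P_\theta\to S(V\oplus\R)$. It has a commuting free action, given in both charts by $q\star(x,u)=(qx,qu)$. The quotient $\Sigma_\theta=P_\theta/\star$ is called a \emph{star sphere} of $V$. The principal action descends to it, and the coordinate $u^{-1}x$ gives an equivariant identification
\[\Sigma_\theta=D(V)\cup_{\sigma_\theta}D(V),\qquad\sigma_\theta(x)=\theta(x)^{-1}x.\]
The maps $\sigma_\theta$ are equivariant and satisfy $\sigma_{\theta'}\sigma_\theta=\sigma_{\theta'\theta}$. We orient $\Sigma_\theta$ by its southern disc.

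Suppose $G$ fixes a point $x\in S(V)$. Then the derivative of $\sigma_\theta$ at $x$ is the linear action of $\theta(x)^{-1}$, so $\sigma_\theta$ preserves orientation. Hence $\Sigma_{\theta'\theta}$ is the equivariant oriented connected sum of $\Sigma_\theta$ and $\Sigma_{\theta'}$, formed at opposite poles.

\section{Kreck--Stolz invariant of the boundary of an $S^3$-manifold}\label{ks}

Let $G$ act isometrically on $(W,h)$. For $\rho>0$, the Cheeger deformation $h_\rho$ is the metric induced on $(W\times G)/G\cong W$ by $h+\rho^2Q$. It tends to $h$ as $\rho\to\infty$.

Let $K_x:\mathfrak g\to T_xW$ send $\xi$ to the value of its action field $\xi^*$. The horizontal vectors at $(x,1)$ are the pairs $E=(X,\zeta)$ with $\zeta=-\rho^{-2}K_x^*X$. For an orthonormal pair of them, O'Neill's formula reads
\begin{equation}\label{oneill}
\sec(E,E')=\langle R_h(X,X')X',X\rangle+\rho^{-2}|\zeta\wedge\zeta'|^2+3|A_EE'|^2,
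\end{equation}
with norms taken in $h+\rho^2Q$. The next lemma is the argument of Lawson and Yau \cite{LY}, carried out for an arbitrary invariant metric; see also \cite{CSS}.

\begin{lem}\label{LY}
If $W$ is closed and connected and the action is nontrivial, then $\scal(h_\rho)>0$ for all small $\rho$.
\end{lem}

\begin{proof}
The first term of \eqref{oneill} is bounded below independently of $\rho$, and the other two are nonnegative. So it suffices to find at each $x$ one plane on which the last two terms add up to at least $c\rho^{-2}$, with $c>0$ independent of $x$ and $\rho$.

Let $\sigma_1\geq\sigma_2$ be the two largest singular values of $K_x$. Let $d(x)$ be the distance to the fixed set, with $d=1$ if that set is empty. Every orbit other than a point has dimension at least two. By compactness, and by linearizing along the fixed set, we get $c_0d\leq\sigma_2\leq\sigma_1\leq C_0d$ for positive constants $c_0,C_0$. Fix a small $\delta>0$.

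Suppose $\sigma_2\geq\delta\rho$. The horizontal lifts of the two singular directions span a plane with $|\zeta\wedge\zeta'|\geq\delta^2/(1+\delta^2)$, as required.

Otherwise $x$ lies within $\delta\rho/c_0$ of a fixed point, and $\sigma_1=O(\delta\rho)$. Let $\xi\in\mathfrak g$ be a unit vector. The isotropy representation at a fixed point is nontrivial and has integer weights, so $\|\nabla\xi^*\|\geq1$ there. For small $\rho$ we can therefore choose orthonormal $X,X'\in T_xW$ with $\langle\nabla_X\xi^*,X'\rangle\geq3/4$. Their horizontal lifts $E,E'$ have $G$-components of length $O(\delta)$. The action field $\bar\xi$ on $W\times G$ has length at most $2\rho$, and its $G$-component has covariant derivative of norm at most one. Thus, for small $\delta$,
\[|\langle A_EE',\bar\xi\rangle|=|\langle\nabla_E\bar\xi,E'\rangle|\geq\tfrac34-O(\delta^2)\geq\tfrac12.\]
Hence $|A_EE'|\geq1/(4\rho)$, while $E,E'$ are nearly orthonormal.
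\end{proof}

\begin{lem}\label{sbound}
Let $W^{4k}$, $k\geq2$, be a compact connected spin manifold with a nontrivial smooth $G$-action. Suppose its boundary $M$ has vanishing real Pontryagin classes. Let $g$ be an invariant metric on $M$ such that $g$ and all $g_\rho$ have positive scalar curvature. Then $s(M,g)=t(W)$. This applies whenever $\sec(g)>0$.
\end{lem}

\begin{proof}
Extend $g$ to an invariant metric $h$ which is a product on an invariant collar. Then $h_\rho$ is a product on this collar and restricts to $g_\rho$. Lemma \ref{LY}, applied to the double of $W$, gives $\scal(h_\rho)>0$ for small $\rho$. By \eqref{st} and deformation invariance, $t(W)=s(M,g_\rho)=s(M,g)$.

If $\sec(g)>0$, then \eqref{oneill} shows that $\sec(g_\rho)\geq0$. It also shows that planes orthogonal to the orbits have positive curvature, and such planes exist at every point.
\end{proof}

\section{Positive curvature on star spheres}\label{curv}

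The existence statement below is due to \cite{HLY,DHZ,GG1}, where two discs are glued along their boundaries. We use the same two curvature estimates, but write down a single smooth metric. Its invariance and its dependence on parameters are then evident.

\begin{prop}\label{pos}
Every $\Sigma_\theta$ has a $G$-invariant metric with $\sec>0$. If $\theta$ depends smoothly on a parameter in a compact manifold, the metric can be chosen to do so as well.
\end{prop}

\begin{proof}
Write the base of $P_\theta$ as $[0,T]\times S(V)$ with collapsed ends, where $t=0$ is the south pole and $T>\pi/2$. The flat connections $u^{-1}du$ of the two charts are $\star$-invariant. Interpolating between them with a cutoff function of $t$, we fix an invariant connection $\omega$ which equals the northern one for $t\geq1$. The metric
\[\hat g=dt^2+F(t)^2g_{S(V)}+r(t)^2Q(\omega,\omega),\qquad r=\eps+\eps^3\phi(t),\]
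is invariant under both actions. By O'Neill's formula, it suffices to make its curvature positive on the $\star$-horizontal planes. We choose a constant $\Lambda$ first, then $T$, $F$ and $\phi$, and $\eps$ last.

\emph{The cap $t\leq1$.} Here we take $F=\sin t$ and $\phi'=-\Lambda\sin t$. For small $\eps$ we have $-r^{-1}\Hess r\geq\frac12\Lambda\eps^2$ on the base. We may also assume that $\eps/2\leq r\leq2\eps$, and that $f=\log r$ satisfies $|\nabla f|\leq1$.

Let $\Omega$ be the curvature of $\omega$, and define $\Omega_\xi$ by $\langle\Omega_\xi X,Y\rangle=Q(\Omega(X,Y),\xi)$. For $\omega$-horizontal lifts $X,Y$ and principal action fields $\xi,\zeta$, the Koszul formula gives
\begin{gather*}
\nabla_XY=\nabla^{\rm base}_XY-\tfrac12\Omega(X,Y),\qquad
\nabla_X\xi=\nabla_\xi X=X(f)\xi+\tfrac{r^2}2\Omega_\xi X,\\
\nabla_\xi\zeta=\tfrac12[\xi,\zeta]-r^2Q(\xi,\zeta)\nabla f.
\end{gather*}
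Differentiating, and using that the derivative of $\Omega(X,Y)$ along $\xi$ is $-[\xi,\Omega(X,Y)]$, we get
\begin{align*}
R(X,\xi)Y={}&r^{-1}\Hess r(X,Y)\,\xi-\tfrac14[\xi,\Omega(X,Y)]-\tfrac{r^2}4\Omega(X,\Omega_\xi Y)\\
&+\tfrac{r^2}2\big((\nabla_X\Omega)_\xi Y+2X(f)\Omega_\xi Y+Y(f)\Omega_\xi X-Q(\xi,\Omega(X,Y))\nabla f\big).
\end{align*}
Use an orthonormal frame $X_i$, $\xi_a/r$, and the convention that $R_{ijij}$ is a sectional curvature. With constants depending only on $\omega$, the last formula and the Bianchi identity give
\begin{gather*}
R_{iajb}=-r^{-1}\Hess r(X_i,X_j)\delta_{ab}-\tfrac14Q([\xi_a,\xi_b],\Omega(X_i,X_j))+O(\eps^2),\\
R_{ijka}=O(\eps),\qquad R_{ijab}=O(1).
\end{gather*}
By O'Neill's formula, $R_{ijkl}$ differs by $O(\eps^2)$ from the tensor of constant curvature one. The fibres are umbilic, so the Gauss and Codazzi equations show that $R_{abcd}$ is the tensor of constant curvature $r^{-2}-|\nabla f|^2$, and that $R_{abci}=O(\eps)$.

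Split a decomposable bivector as $\alpha+\beta+\nu$, into its horizontal, mixed and vertical parts. Decomposability gives
\[\beta_{ia}\beta_{jb}-\beta_{ib}\beta_{ja}=\alpha_{ij}\nu_{ab}.\]
So the bracket term of $R_{iajb}$, which is skew in $a$ and $b$, contributes only $O(|\alpha||\nu|)$. Put $(x_1,x_2,x_3)=(|\alpha|,\eps|\beta|,|\nu|/\eps)$. The curvature of the bivector is then at least
\[(1-C\eps^2)x_1^2+(\tfrac12\Lambda-C)x_2^2+\tfrac18x_3^2-Cx_1x_2-C\eps(x_1+x_2)x_3,\]
where $C$ depends only on $\omega$. Fix $\Lambda=(C+1)^2$. This form is positive definite at $\eps=0$, and hence for small $\eps$. So all planes over the cap have positive curvature.

\emph{The region $t\geq1$.} Here $\hat g$ is a doubly warped product. Let $\kappa$ be the maximum of $|\xi x|$ over unit vectors $\xi\in\mathfrak g$ and $x\in V$. As in Section \ref{ks}, the $\star$-horizontal vectors have the form $c\,\partial_t+X+SX$. Here $X$ is tangent to $S(V)$, and $S$ is a linear map into the tangent space of $G$ with $\|S\|\leq\kappa F/r$. For two such vectors put
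\[Y=c_1X_2-c_2X_1,\qquad\alpha=X_1\wedge X_2,\qquad\beta=X_1\wedge SX_2-X_2\wedge SX_1.\]
If the vectors are independent then $(Y,\alpha)\neq0$. Their unnormalized curvature is
\[-\frac{F''}F|Y|^2-\frac{r''}r|SY|^2+\frac{1-F'^2}{F^2}|\alpha|^2-\frac{F'r'}{Fr}|\beta|^2+\frac{1-r'^2}{r^2}|SX_1\wedge SX_2|^2.\]
Since $\beta$ depends linearly on $\alpha$, we may take $X_1\perp X_2$ to see that $|\beta|^2\leq2\|S\|^2|\alpha|^2$. Suppose $\phi\geq0$, so that $r\geq\eps$, and take $\eps$ so small that $|r'|\leq1$. The curvature is then positive provided that, on $[1,T)$,
\begin{equation}\label{ode}
-F''>\kappa^2F^3\max(\phi'',0),\qquad1-F'^2>2\kappa^2F^3\max(F'\phi',0).
\end{equation}

To arrange this, choose $\delta\in(0,\frac14)$ and $F_0\in(0,1)$ with
\[\delta^2+2\kappa^2\Lambda\delta<1,\qquad5\kappa^2\Lambda F_0^3<1.\]
Take a smooth function $w$ on $[0,1]$ with $w'<0$ on $(0,1]$ and $w(F_0)<\delta^2$. We require $w(x)=1-x^2$ near $1$, and $w(x)=1-cx^2$ near $0$ for some $c>0$. Let $F=\sin t$ on $[0,\pi/2]$, and continue it as the strictly decreasing solution of $F'^2=w(F)$ until it vanishes. This defines $T$. We have $F''<0$ on $(0,T)$, and the base is round near the north pole. Moreover $F\leq F_0$ wherever $F'\leq-\delta$.

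On $[1,\pi/2]$ let $\phi'$ be nonincreasing and equal to $-\Lambda$ near $\pi/2$. On $[\pi/2,T]$ put $\phi'=-\Lambda\chi(F')$, where $\chi=0$ on $[-1,-\frac12]$, $\chi=1$ on $[-\delta,0]$, and $0\leq\chi'\leq5$. Normalize by $\phi(T)=0$, so that $\phi\geq0$.

The right sides of \eqref{ode} vanish where $F'\geq0$ or $F'\leq-\frac12$. Where $-\delta\leq F'\leq0$ we have $\phi''=0$, and \eqref{ode} follows from the choice of $\delta$. Where $-\frac12\leq F'\leq-\delta$ we have $\phi''\leq5\Lambda|F''|$, and \eqref{ode} follows from the choice of $F_0$. Finally, near the north pole $\hat g$ is a product of two positively curved metrics. Horizontal planes project injectively to the base, so they have positive curvature there too.

In a compact family, $\omega$ varies smoothly and the constants $C$, $\Lambda$, $\eps$ can be chosen uniformly.
\end{proof}

\section{Computation of $s$ and proof of Theorems \ref{A} and \ref{B}}\label{comp}

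Let $V$ be a nontrivial representation of dimension $4k-1\geq7$ which has a nonzero fixed vector. For $\theta\in\mathcal G(V)$, let $s(\theta)$ be the $s$ invariant of an invariant positively curved metric on $\Sigma_\theta$.

\begin{lem}\label{add}
The number $s(\theta)$ does not depend on the metric, and $s:\mathcal G(V)\to\Q$ is a homomorphism.
\end{lem}

\begin{proof}
Apply Lemma \ref{sbound} first to $\Sigma_\theta\times[0,1]$. Then apply it to the bordism from $\Sigma_\theta\sqcup\Sigma_{\theta'}$ to $\Sigma_{\theta'\theta}$ obtained by attaching the equivariant 1-handle $D(V)\times[0,1]$ at two poles. Both bordisms have positive-degree cohomology only in degree $4k-1$, so $t$ vanishes on them.
\end{proof}

\subsection{Dimension 7}

\begin{proof}[Proof of Theorem \ref{B}]
Consider the commuting actions on $\mathrm{Sp}(2)$ given by
\[A\cdot p=A\diag(1,p),\qquad q\star A=qA\diag(\bar q,1).\]
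The first column identifies the quotient by the first action with $S^7\subset\HH^2$, and $\star$ acts there by conjugation. Write $\HH^2=V\oplus\R$, with poles $(\pm1,0)$. The fibres over the poles consist of the matrices $\diag(\pm1,u)$, on which $\star$ acts by $u\mapsto qu$. Parallel transport along meridians, for a $\star$-invariant connection, therefore identifies $\mathrm{Sp}(2)$ with $P_\theta$ for some $\theta\in\mathcal G(V)$. The quotient $\Sigma_\theta$ is the sphere of \cite{GM}.

The action $(q_1,q_2)A=q_1A\diag(\bar q_2,1)$ of $G\times G$ is free, with quotient $S^4$. Let $W\to S^4$ be the disc bundle associated to the representation $x\mapsto q_1x\bar q_2$ on $\HH$. Its boundary is $\Sigma_\theta$. The principal action commutes with $G\times G$, so it extends to $W$.

Let $\mathcal L_1,\mathcal L_2$ be the quaternionic line bundles of the two factors, with second Chern classes $u_1,u_2$. Then $\mathcal L_1$ is the Hopf bundle. The matrix $A$ defines an isomorphism $\mathcal L_2\oplus\HH\cong\mathcal L_1\oplus\mathcal L_1$, so $u_2=2u_1$. Thus the disc bundle has Euler class $\pm(u_1-u_2)=\mp u_1$, and $p_1=-2(u_1+u_2)=-6u_1$. Lemma \ref{sbound} gives
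\[s(\theta)=\pm\left(\frac1{224}-\frac{36}{896}\right)=\mp\frac1{28}.\]
By Lemma \ref{add}, every element of $\frac1{28}\Z$ equals $s(\theta^i)$ for some $i\in\Z$. If it lies in $\mu(\Sigma)+\Z$, then $\Sigma_{\theta^i}$ is orientation-preserving diffeomorphic to $\Sigma$. The action of $G$ on $V$, and hence on $\Sigma_{\theta^i}$, has kernel $\{\pm1\}$.
\end{proof}

\subsection{Higher dimensions}\label{high}
Let $m=k-1\geq2$ and $V=\R^3\oplus\HH^m$, with $G$ acting by left multiplication on $\HH^m$. By a \emph{twist} we mean a smooth map $\gamma:\R^3\times S^{4m-1}\to G$ which equals $1$ outside a compact set and satisfies $\gamma(p,qw)=q\gamma(p,w)q^{-1}$. It defines $\theta_\gamma\in\mathcal G(V)$ by
\[\theta_\gamma(p,w)=\gamma(p/|w|,w/|w|),\]
extended by $1$ where $w=0$.

Write $S^4=\R^4\cup\{\infty\}$. Cut $S^4\times S^{4m-1}$ along the equator and reglue by $(p,w)\mapsto(p,\gamma(p,w)^{-1}w)$. This gives a principal $G$-bundle $E_\gamma$ over $Z=S^4\times\HP^{m-1}$. Every principal $G$-bundle over $Z$ which restricts to the Hopf bundle over $\{\infty\}\times\HP^{m-1}$ arises in this way, since its clutching family can be normalized to be trivial near $\infty$.

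Let $y$ generate $H^4(S^4)$, and let $u\in H^4(\HP^{m-1})$ be minus the second Chern class of the Hopf bundle. The quaternionic line bundle $\mathcal L$ of $E_\gamma$ satisfies
\[v:=-c_2(\mathcal L)=u+\ell y\]
for an integer $\ell=\ell(\gamma)$. The next lemma is also proved in \cite{CDZ,GG2}.

\begin{lem}\label{exist}
There is a twist with $\ell\neq0$.
\end{lem}

\begin{proof}
Put $Z_i=(S^4\times\HP^i)\cup(\{\infty\}\times\HP^{m-1})$. On the wedge $Z_0$ there is a bundle with $\ell=1$. For $1\leq i\leq m-1$, the obstruction to extending a bundle from $Z_{i-1}$ to $Z_i$ lies in
\[H^{4i+4}(Z_i,Z_{i-1};\pi_{4i+2}(S^3))\cong\pi_{4i+2}(S^3),\]
which is finite. Pulling back by a based map of degree $d$ on $S^4$ multiplies both $\ell$ and the obstruction by $d$. So we can kill the obstructions in turn while keeping $\ell\neq0$.
\end{proof}

Define numbers $\alpha_k$ and $\lambda_k$ by the expansions
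\[\frac{\sinh x}x=\sum_k\alpha_k\left(2\sinh\frac x2\right)^{2k},\qquad\frac{\tanh2x}{2x}=\sum_k\lambda_k(\tanh x)^{2k}.\]
The following formula lifts the Eells--Kuiper computation of \cite{GG2} to $\Q$.

\begin{prop}\label{sform}
$s(\theta_\gamma)=\pm\ell(\gamma)\,(\alpha_k+\tau_k\lambda_k)$.
\end{prop}

\begin{proof}
The map $(p,w)\mapsto(p/|w|,w/|w|)$ identifies the complement of the fixed 3-sphere in $S(\R^4\oplus\HH^m)$ with $\R^4\times S^{4m-1}$. Hence $\Sigma_{\theta_\gamma}$ is obtained from $E_\gamma$ by equivariant surgery on the sphere $\{\infty\}\times S^{4m-1}$. It therefore bounds
\[W=D(\mathcal L)\cup(D^4\times D^{4m}).\]
The action extends to $W$, because $D(\mathcal L)$ is the mapping cylinder of $E_\gamma\to Z$. By Lemma \ref{sbound}, it remains to compute $t(W)$.

The core of the handle, together with the part of $D(\mathcal L)$ over $\{\infty\}\times\HP^{m-1}$, forms a submanifold $Y\cong\HP^m$ with trivial normal bundle. It meets the zero section $Z$ transversely in $\HP^{m-1}$, and $W\simeq Z\cup Y$. Consequently $W$ is spin, $H^4(W)\cong H^4(Z)$, and $H^*(W)$ injects into $H^*(Z)\oplus H^*(Y)$. For $1\leq i\leq m$, the group $H^{4i}(W)$ has basis $u^i,\ yu^{i-1}$, and there is no other cohomology in positive degrees. These classes lift uniquely to $(W,\partial W)$.

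Up to sign, $y$ is Poincar\'e dual to $Y$ and $v$ is Poincar\'e dual to $Z$, as one sees by restricting to $Z$. Since $y|_Y=0$, products divisible by $y^2$ integrate to zero. Since $u^m|_Z=0$, we have $\int_Wvu^m=0$. For one orientation of $W$ it follows that
\begin{equation}\label{int}
\int_Wyu^m=1,\qquad\int_Wu^{m+1}=-\ell.
\end{equation}
The middle cohomology is either zero or of rank two with an isotropic vector, so $\sign(W)=0$.

Recall that $p(\HP^i)=(1+u)^{2i+2}(1+4u)^{-1}$ and $p(\mathcal L)=(1+v)^2$. Restricting to $Z$ and to $Y$ shows that
\[p(W)=(1+u)^{2m}(1+4u)^{-1}(1+v)^2\]
in degrees at most $4m$. As $p_k$ does not occur in $\hat A_k+\tau_kL_k$, we may use this expression formally in degree $4k$ as well.

Consider a multiplicative sequence with characteristic series $q(u)$. Put $\eta=q^2$, $\varphi=u/\eta$ and $h(u)=1/q(4u)$. Its value on $p(W)$ is $\eta^mh\cdot(\eta+\ell y\eta')$. By \eqref{int}, the integral of this class is $\ell$ times the coefficient of $u^{m+1}$ in $\eta^mh\,(u\eta'-\eta)$. Since $u\eta'-\eta=-u^2\varphi'/\varphi^2$, the integral equals
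\[-\ell\operatorname*{Res}_{u=0}\frac{h\,d\varphi}{\varphi^{m+2}}.\]
The residue is the coefficient of $\varphi^k$ in $h$. Write $u=x^2$. For $\hat A$ we have $\varphi=4\sinh^2(x/2)$ and $h=\sinh x/x$. For $L$ we have $\varphi=\tanh^2x$ and $h=\tanh(2x)/2x$. Thus $t(W)=\ell(\alpha_k+\tau_k\lambda_k)$.
\end{proof}

The next lemma also follows from the 2-adic valuations computed in \cite{GG2}. We give a direct estimate.

\begin{lem}\label{nonzero}
$\alpha_k+\tau_k\lambda_k\neq0$ for all $k\geq3$.
\end{lem}

\begin{proof}
As a function of $\varphi=4\sinh^2(x/2)$, the function $f=\cosh(tx)$ satisfies $\varphi(\varphi+4)f''+(\varphi+2)f'=t^2f$. Hence its coefficient of $\varphi^k$ is $\frac1{(2k)!}\prod_{i=0}^{k-1}(t^2-i^2)$. Integrating over $0\leq t\leq1$ gives
\[|\alpha_k|=\frac1{(2k)!}\int_0^1t^2(1-t^2)\prod_{i=2}^{k-1}(i^2-t^2)\,dt\ \geq\ \beta_k:=\frac2{15\,(2k)!}\prod_{i=2}^{k-1}(i^2-1).\]

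Now put $\psi=\tanh^2x$. The series $x/\tanh x=\sum\psi^i/(2i+1)$ has positive, logarithmically convex coefficients. By Kaluza's theorem \cite{Ka}, its reciprocal has the form $1-\sum_{i\geq1}b_i\psi^i$ with all $b_i\geq0$. The reciprocal is positive for $0<\psi<1$, so $\sum b_i\leq1$. Since
\[\frac{\tanh2x}{2x}=\frac1{1+\psi}\cdot\frac{\tanh x}x,\]
we get $|\lambda_k|\leq2$.

Finally, $\beta_3=\frac1{1800}>\frac1{1984}=2\tau_3$. For $k\geq3$ we have $\beta_{k+1}/\beta_k=\frac{k-1}{4k+2}\geq\frac17$, while $\tau_{k+1}/\tau_k<\frac1{16}$. So $|\alpha_k|>\tau_k|\lambda_k|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For $k=2$, combine Theorem \ref{B} with Lemma \ref{comps}. For $k\geq3$, let $\Sigma=\Sigma_{\theta'}$ with $\theta'\in\mathcal G(\R^3\oplus\HH^{k-1})$. The standard sphere is the case $\theta'=1$. By Lemma \ref{exist}, Proposition \ref{sform} and Lemma \ref{nonzero}, there is a $\theta$ with $s(\theta)\neq0$. Let $N$ be the order of the finite group $\Theta_{4k-1}$ \cite{KM}. The spheres $\Sigma_{\theta'\theta^{iN}}$, $i\in\Z$, are all diffeomorphic to $\Sigma$. They carry positively curved metrics with
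\[s=s(\theta')+iN\,s(\theta).\]
So $|s|$ is unbounded, and Lemma \ref{comps} applies.
\end{proof}

\section{Families of spheres and proof of Theorem \ref{Dthm}}\label{fam}

The group defining $\Mp^{x_0}(S^n)$ acts freely, and the quotient map is a principal bundle. Hence a smooth $S^n$-bundle over $S^j$, with a framed section and positively curved fibre metrics, defines a map from $S^j$ to $\Mp^{x_0}(S^n)$. If that map is null-homotopic, all these data extend over $D^{j+1}$; see \cite{BHSW}.

\begin{proof}[Proof of Theorem \ref{Dthm}]
Write $n=4m+3-j$ with $m\geq2$, and put $V=\R^{3-j}\oplus\HH^m$. Let $\gamma$ be a twist with $\ell\neq0$. Splitting $\R^3=\R^j\times\R^{3-j}$, we obtain a family
\[\theta_z(p,w)=\gamma\big((z,p/|w|),w/|w|\big)\]
in $\mathcal G(V)$, parametrized by $z\in S^j=\R^j\cup\{\infty\}$ and trivial near $\infty$. Proposition \ref{pos} gives a bundle $E\to S^j$ with fibres $(\Sigma_{\theta_z},g_z)$. The north poles form a framed section, so $E$ defines an element of $\pi_j(\Mp^{x_0}(S^n))$. Its $N$-th multiple is obtained by precomposing $\gamma$ with a map of degree $N$ on $S^j$, which multiplies $\ell$ by $N$. So it suffices to show that the element is nonzero whenever $\ell\neq0$.

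The manifold $E$ is obtained from $S^j\times S(V\oplus\R)$ by regluing with $\gamma$. In a stereographic chart $\R^j\times V=\R^3\oplus\HH^m$, the regluing takes place along a compact part of a hypersurface of the form $|w|=h(p)>0$. The same description applies to $\Sigma_{\theta_\gamma}$ in a stereographic chart. The two regluings are matched by a compactly supported equivariant diffeomorphism, which reparametrizes $\R^3$ and rescales $w$. Thus $E$ is the equivariant connected sum $\Sigma_{\theta_\gamma}\#(S^j\times S^n)$. It bounds the spin $G$-manifold
\[W'=W\,\natural\,(D^{j+1}\times S^n),\]
with $W$ as in Proposition \ref{sform}. We have $t(W')=\pm t(W)\neq0$.

Choose a $G$-invariant horizontal distribution on $E$. Let $g^R$ be the submersion metric with fibre metrics $g_z$ over a round base of radius $R$. As $R\to\infty$, its curvature tensor converges uniformly to that of the products $\R^j\times(\Sigma_{\theta_z},g_z)$. So its sectional curvature is at least $-o(1)$, and is uniformly positive on planes tangent to the fibres. At each point some such plane is orthogonal to the $G$-orbit. By \eqref{oneill}, for large $R$ the metric $g^R$ and all its Cheeger deformations have positive scalar curvature. Lemma \ref{sbound} gives $s(E,g^R)=t(W')\neq0$.

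If our element were zero, $E$ would bound a bundle $\bar E\cong D^{j+1}\times S^n$ with positively curved fibres. It induces the same spin structure on $E$ as $W'$ does, because in both cases the framed section bounds a framed disc. For large $R$, the metric $g^R$ extends to a submersion metric on $\bar E$ which is a product near $E$ and has $\scal>0$. Then \eqref{st} gives $s(E,g^R)=t(\bar E)=0$, a contradiction.
\end{proof}

\section{Diffeomorphism invariants of $\Mab$ and proof of Theorem \ref{C}}\label{mab}

We recall the definition from \cite{GKS}. Let $\underline a,\underline b$ be triples of integers congruent to $1$ mod $4$, with $\gcd(a_1,a_2\pm a_3)=\gcd(b_1,b_2\pm b_3)=1$. Let $Q_8\subset G$ be the quaternion group, and put $K_-=\{e^{it}\}Q_8$ and $K_+=\{e^{jt}\}Q_8$. Embed these groups in $G^3$ diagonally on $Q_8$, and with weights $\underline a$ and $\underline b$ on the two circles. Then
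\[P=(G^3\times_{K_-}D^2)\cup_{G^3/Q_8}(G^3\times_{K_+}D^2),\qquad M=\Mab=(1\times\Delta G)\backslash P,\]
where the circles act on $D^2$ with weight $4$. The manifold $M$ is 2-connected.

Write $M=M_-\cup_{M_0}M_+$ for the induced decomposition. The hypersurface $M_0=(S^3\times S^3)/Q_8$ does not depend on $\underline a,\underline b$. As in \cite{G2}, we orient $M$ by a fixed orientation of $M_0$ and the normal pointing into $M_+$. In this section we put
\[A=\frac{a_2^2-a_3^2}8,\qquad B=\frac{b_2^2-b_3^2}8,\qquad n=a_1^2B-b_1^2A.\]
Note that $\gcd(a_1^2,8A)=\gcd(b_1^2,8B)=1$.

Part (2) of the next lemma extends the computation of $p_1$ made in \cite{G2} for coprime $a_1,b_1$. Part (3) is the formula of \cite{GKSl}, where it is stated up to sign. We need to know that the sign is uniform.

\begin{lem}\label{inv}
Let $\Gamma=\{(\xi,\eta)\in\Z^2:\xi\equiv\eta\bmod8\}$, and let $\Gamma_0\subset\Gamma$ be generated by $(a_1^2,b_1^2)$ and $(8A,8B)$. There is an isomorphism $H^4(M)\cong\Gamma/\Gamma_0$ with the following properties.
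\begin{enumerate}
\item The class $\mathbf 1$ of $(8,0)$ is a generator. It has order $|n|$ if $n\neq0$.
\item The class $\frac{p_1}2(M)$ is represented by $(2a_3^2+8,\,2b_3^2+8)$.
\item If $n\neq0$, then $\lk(\mathbf 1,\mathbf 1)=\pm\nu/n$, with a sign independent of $\underline a,\underline b$. Here $\nu$ is the unique residue satisfying $\nu\,(a_1^2,A)\equiv(b_1^2,B)\bmod n$.
\end{enumerate}
\end{lem}

\begin{proof}
The Borel construction $X=EG^3\times_{G^3}P$ is 2-connected. It decomposes as $X_-\cup_{X_0}X_+$, with $X_\pm\simeq BK_\pm$ and $X_0\simeq BQ_8$. All three pieces have $H^1=H^3=0$. Each $BK_\pm$ is an $\R P^2$-bundle over $BG$, so $H^4(BK_\pm)\cong\Z$ is pulled back from $BG$. The generator restricts to the square of a generator on the circle, and to a generator of $H^4(BQ_8)\cong\Z_8$. By Mayer--Vietoris, $H^4(X)=\Gamma$, and classes are determined by their restrictions to the two circles.

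Up to homotopy, $M$ is a bundle over $X$ with fibre $G^3/(1\times\Delta G)=S^3\times S^3$. It is the fibre product of the sphere bundles of the representations $x\mapsto q_1x$ and $x\mapsto q_2x\bar q_3$. With suitable orientations, their Euler classes are $(a_1^2,b_1^2)$ and $(8A,8B)$. Over $X$, and over each of its three pieces $X_*$, the Serre spectral sequence gives an exact sequence
\[H^3(X_*)\to H^3(M_*)\to\Z^2\to H^4(X_*)\to H^4(M_*)\to0,\]
whose middle map is given by the Euler classes. Hence $H^4(M)=\Gamma/\Gamma_0$ and $H^4(M_\pm)=0$. Also $H^3(M_0)=8\Z\oplus\Z$. In its basis $(8,0),(0,1)$, the subgroups $H^3(M_\pm)$ are generated by
\[w_-=(A,-a_1^2),\qquad w_+=(B,-b_1^2).\]

The class $(8,0)\in\Gamma$ comes from a generator of $H^4(X,X_+)\cong H^4(X_-,X_0)$. The pair $(X_-,X_0)$ has no cohomology in degrees $0$ and $1$. So the relative spectral sequence shows that
\[H^4(X_-,X_0)\cong H^4(M_-,M_0)=H^3(M_0)/\Z w_-.\]
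It follows that $\mathbf 1=\pm\delta w$, where $\delta$ is the Mayer--Vietoris coboundary and $w=(e_1,e_0)$ satisfies $\det(w_-,w)=e_1a_1^2+e_0A=1$. The map $\delta$ is onto and vanishes on $w_-$, so $\mathbf 1$ is a generator. If $n\neq0$, the index of $\Gamma_0$ in $\Gamma$ is $|n|$. This proves (1).

The equivariant bundle $TP$ defines a bundle $T$ on $X$. Let $\mathrm{ad}_2$ be the adjoint bundle of the second factor of $G^3$. Then $T-\mathrm{ad}_2$ pulls back stably to $TM$. On the circle of $K_-$, the nonzero rotation weights of $T$ are $2a_1,2a_2,2a_3,4$, and that of $\mathrm{ad}_2$ is $2a_2$. The same holds for $K_+$ with $\underline b$. Since $X$ is 2-connected and $\Gamma$ is torsion free,
\[\tfrac{p_1}2(T-\mathrm{ad}_2)=(2a_1^2+2a_3^2+8,\ 2b_1^2+2b_3^2+8).\]
Reducing modulo $\Gamma_0$ gives (2).

Finally let $n=\det(w_-,w_+)\neq0$. Write $w=c_-w_-+c_+w_+$ with $c_\pm\in\Q$. Then $c_-=-\nu/n$, where $\nu=e_1b_1^2+e_0B$. The classes $c_-w_-$ on $M_-$ and $-c_+w_+$ on $M_+$ agree on $M_0$ modulo $\Z$. They glue to a class $\hat x\in H^3(M;\Q/\Z)$ with Bockstein $\pm\delta w$. Therefore
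\[\lk(\mathbf 1,\mathbf 1)=\pm\langle\hat x\cup\delta w,[M]\rangle=\pm c_-\langle w_-\cup w,[M_0]\rangle=\pm c_-.\]
In the last step we used that the cup product on $H^3(M_0)$ is skew and unimodular, and so equals $\pm\det$. Each sign depends only on conventions and on the fixed oriented manifold $M_0$. The congruence for $\nu$ follows from $a_1^2B\equiv b_1^2A\bmod n$, and it determines $\nu$ because $\gcd(a_1^2,A)=1$.
\end{proof}

If $n=0$, then $a_1=b_1$ and $A=B$. In that case $\Gamma_0$ is generated by $(1,1)$, and (2) shows that $p_1$ has infinite order unless $\underline a=\underline b$.

\begin{proof}[Proof of Theorem \ref{C}]
Let $n\neq0$. By \cite[Section 5]{G2}, $\Mab$ has a metric with $\sec\geq0$ and $\scal>0$ for which
\begin{equation}\label{good}
s=\frac{a_1^2b_1^2m^2-|n|}{2^5\cdot7\,n}-D(a_1;4,a_3+a_2,a_3-a_2)+D(b_1;4,b_3+b_2,b_3-b_2).
\end{equation}
Here
\[8a_1^2b_1^2\,m=a_1^2(b_2^2+b_3^2+8)-b_1^2(a_2^2+a_3^2+8).\]
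The Dedekind sum has the form $D(q;p_1,p_2,p_3)=\sum_ip_iT_i$, where each $T_i$ is a trigonometric sum depending only on $q$ and on $p_1,p_2,p_3$ modulo $2q$.

Put $x_a=a_2+a_3$ and $d_a=a_2-a_3$, and define $x_b,d_b$ likewise. We use the family introduced in \cite{G2}. For $i\in\Z$, let $M_i$ have the parameters $a_1,b_1,d_a,d_b$ of $M$, together with
\[x_a(i)=x_a-2a_1^2d_b\,i,\qquad x_b(i)=x_b-2b_1^2d_a\,i.\]
Since $4$ divides $d_a$ and $d_b$, the congruence and gcd conditions still hold. The quantity $8n=a_1^2x_bd_b-b_1^2x_ad_a$ does not change.

The Dedekind sums in \eqref{good} are affine functions of $i$. (They are treated as constant in \cite{G2}, a harmless oversight.) The quantity $m$ is a polynomial in $i$, whose linear and quadratic coefficients are nonzero multiples of
\[x_bd_a-x_ad_b\qquad\text{and}\qquad b_1^2d_a^2-a_1^2d_b^2.\]
Suppose both vanish. Then either $d_a=d_b=0$, or $d_a\neq0$ and $8nd_a=x_a(a_1^2d_b^2-b_1^2d_a^2)=0$. Each case contradicts $n\neq0$. So $m$ is nonconstant, and the value $s(i)$ of \eqref{good} on $M_i$ is a polynomial of degree $2$ or $4$. Its values are rational, hence so are its coefficients.

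Let $N$ be a positive common multiple of $8n$ and of the denominators of these coefficients, and let $i\in N\Z$. Then $s(i)\equiv s(0)\bmod\Z$, so $\mu(M_i)=\mu(M)$. Moreover, the parameters of $M_i$ and $M$ are congruent modulo $8n$, and $8n\Z^2\subset n\Gamma\subset\Gamma_0$. So the lattice $\Gamma_0$ of $M_i$ is contained in that of $M$. Both have index $|n|$, so they are equal. The numbers $A$ and $B$ are unchanged modulo $n$, and hence so is $\nu$. By Lemma \ref{inv}, the identity of $\Gamma$ induces an isomorphism $H^4(M_i)\to H^4(M)$ preserving $\frac{p_1}2$ and the linking form.

Theorem \ref{CN} now shows that $M_i$ is diffeomorphic to $M$ for every $i\in N\Z$. Since $|s(i)|\to\infty$, Lemma \ref{comps} completes the proof.
\end{proof}

\end{document}
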